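\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Fluctuations of return times to balls]{Fluctuations of return times to balls for typical nonuniformly expanding maps}
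\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study return times to small balls, and the measure of these balls, for equilibrium states of expanding and non-uniformly expanding maps in any dimension. No conformality, domination, bunching or skew-product structure is assumed. For almost every smooth map, and simultaneously for all smooth potentials, we express both quantities through Birkhoff sums and the singular values of the derivative, and we prove an invariance principle for those singular values. It follows that the dimension of the equilibrium state is its Lyapunov dimension $D$, and that return times have log-normal fluctuations around $r^{-D}$ when $D$ is not an integer. At integer values of $D$ the limit law is that of the minimum of a Brownian motion over an interval.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a smooth map preserving a probability measure $\mu$. By Poincar\'e's theorem the return time
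$$
\tau_r(x)=\inf\{k\ge1: f^k(x)\in B(x,r)\}
$$
is finite almost everywhere. A quantitative theory of recurrence has to answer two questions.

\smallskip
1. At what rate does $\tau_r$ grow as $r\to0$, in terms of entropy and Lyapunov exponents?

2. What are the size and the law of the deviations from that rate?
\smallskip

For cylinders in place of balls both questions are well understood. The rate is the entropy, by Ornstein and Weiss~\cite{OW93}. Log-normal fluctuations were obtained by Kontoyiannis~\cite{Kon98} for mixing processes, by Collet, Galves, Schmitt~\cite{CGS99} for Gibbs measures, and by Saussol~\cite{Sau01} from exponential return time statistics. Varandas~\cite{Var08} proved them for the robust class of multidimensional non-uniformly expanding maps of Oliveira and Viana~\cite{OV08}, and singled out the passage from cylinders to balls as a major obstacle in higher dimension.

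The obstacle is geometric. For a conformal map a ball is comparable to a cylinder. Otherwise it cuts across exponentially many long and thin cylinders, and its measure depends on how they are placed. At first order, the recurrence rate of a rapidly mixing system equals the pointwise dimension, by Barreira, Saussol~\cite{BS01} and Saussol~\cite{Sau06}. The dimension is given by the formula of Ledrappier and Young~\cite{LY85} (see \cite{QX08} for endomorphisms), whose terms are usually unknown. In the spirit of Kaplan and Yorke~\cite{KY79} one expects it to be typically the Lyapunov dimension. Results of this kind are due to Falconer~\cite{Fal88} and Jordan, Pollicott, Simon~\cite{JPS07} for affine systems; to Ledrappier, Young~\cite{LY88} for random diffeomorphisms; and to Feng, Simon~\cite{FS22} under a transversality condition, which they verify for systems with triangular derivatives and for products of conformal ones. At second order, the closest work is that of Leplaideur and Saussol~\cite{LS12}, who proved a central limit theorem for the measure of balls for a class of expanding skew products. Going further requires limit theorems for the singular values of $Df^n$. These are known under domination, for independent matrices~\cite{LP82}, and for typical fiber-bunched cocycles~\cite{PP22,DKP22}.

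In this article we answer both questions for almost every map, in every dimension and with no assumption on the derivative other than non-uniform expansion. The results cover all mixing repellers in the torus and robust classes of non-uniformly expanding maps of the kind studied in \cite{OV08,Var08}. The fluctuations are Gaussian when the dimension is not an integer. A different, non-symmetric law appears at integer dimensions.

The proofs use one mechanism twice. A typical orbit segment of length $n^3$ does not return within distance $e^{-n^{\vep}}$ of itself. A perturbation supported at that scale therefore acts on the segment only once, and it makes the value and the derivative of the map at that instant random. Randomness of the derivative prevents cancellations in products of matrices, so that the logarithms of the singular values are almost additive. Randomness of the value spreads out the orbits that have just separated from a given one, and this determines the measure of balls. The errors are $n^{o(1)}$ on the logarithmic scale, well below the order $\sqrt n$ of the fluctuations.

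Several ideas have earlier sources. The notion of typical map follows Hunt, Sauer, Yorke~\cite{HSY92}, and random series of perturbations were used by Tsujii~\cite{Tsu05} and by Kaloshin and Hunt~\cite{KH07}. Sorting pairs of points by their separation time is Falconer's method \cite{Fal88}; first order analogues of our formula for self-affine measures appear in \cite{JPS07,FLM23}. That noise prevents cancellations in matrix products is an idea used in \cite{LY91}. The comparison between return times and measures of balls follows \cite{BS01,Sau06}.

The restriction to almost every map cannot be removed (Remark~\ref{r.product}). We do not treat maps that are only $C^1$, or diffeomorphisms. The limiting variance is allowed to vanish, and we prove that it is positive only for the open sets of examples in Subsection~\ref{ss.examples}.

The results are stated in Section~\ref{s.statement}. Section~\ref{s.prelim} contains the deterministic estimates and Section~\ref{s.random} the probabilistic ones. In Section~\ref{s.balls} we compute the measure of balls and the return times, and in Section~\ref{s.fluct} we obtain their fluctuations.

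\section{Statement of the results}\label{s.statement}

\subsection{Setting}

Let $M=\R^d/\Z^d$ with the flat metric. Fix a $C^\infty$ function $\zeta:\R^d\to[0,1]$, equal to $1$ on $[-1,1]^d$ and supported in $(-2,2)^d$. Consider the indices $i=(j,z)$ with $j\ge3$ and $z\in 2^{-j}\Z^d/\Z^d$. We call $j$ the \emph{level} of $i$ and set
$$
T_i=z+2^{-j}(-1,1)^d,\qquad T_i^*=z+2^{-j}(-2,2)^d .
$$
The cubes $T_i$ of any given level cover $M$. Let $\omega_i=(v_i,A_i)\in\R^d\times\R^{d\times d}$ be independent and uniformly distributed in $[-1,1]^{d+d^2}$, and put
$$
p_\omega(x)=\sum_{i=(j,z)}e^{-j^2}\,\zeta\big(2^j(x-z)\big)\,\big(v_i+A_i(x-z)\big).
$$
The series converges in $C^\infty(M,\R^d)$, uniformly in $\omega$.

\begin{definition}
A property holds for \emph{almost every map} if, for every $f_0\in C^2(M,M)$, it holds for $f_\omega=f_0+p_\omega$ for all $\omega$ outside a set of probability zero.
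\end{definition}

This is typicality in the sense of prevalence \cite{HSY92}, with an explicit probe measure. Every $C^\infty$ neighborhood of zero contains $p_\omega$ with positive probability. So such a property holds, in particular, on a dense subset of $C^k(M,M)$ for every $2\le k\le\infty$.

We also fix a H\"older function $\phi_0$, which may be zero, and consider the space of potentials
$$
\cP=\{\beta\phi_0+u:\ \beta\in\R,\ u\in C^\infty(M)\}.
$$
The exceptional set of maps will depend on $\phi_0$, but not on the element of $\cP$.

\subsection{Equilibrium states}

Let $\mu$ be an $f$-invariant probability measure with support $\Lambda$ and entropy $h$. Given a potential $\phi$, put $P=h+\int\phi\,d\mu$ and $\psi=\phi-P$. We write $S_n\psi=\sum_{a<n}\psi\circ f^a$ and, for an open set $U$, $U_n=\bigcap_{0\le a<n}f^{-a}(U)$.

\begin{definition}
We call $\mu$ a \emph{regular equilibrium state} for $\phi$ if $\det Df\ne0$ on $\Lambda$ and there are an open set $U\supset\Lambda$ and constants $C,c>0$ such that, for all $n\ge1$:
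\begin{itemize}
\item[(H1)] $S_n\psi\le C-cn$ on $\Lambda$, and $\mu(E)\le C\sup_E e^{S_n\psi}$ for every Borel set $E\subset\Lambda$ on which $f^n$ is injective;
\item[(H2)] $\sum_{y\in U_n\cap f^{-n}(z)}e^{S_n\psi(y)}\le C$ for every $z\in M$;
\item[(H3)] $\mu\{x:\|Df^n(x)^{-1}\|>e^{-cn}\}\le Ce^{-cn}$;
\item[(H4)] for every Lipschitz function $u$ and bounded measurable function $v$,
$$
\Big|\int u\,(v\circ f^n)\,d\mu-\int u\,d\mu\int v\,d\mu\Big|\le Ce^{-cn}\|u\|_{\rm Lip}\|v\|_\infty .
$$
\end{itemize}
\end{definition}

There are two main families of examples. The first consists of the equilibrium states of H\"older potentials on topologically mixing repellers with more than one point, including expanding maps of $M$. Here (H1)--(H4) are standard consequences of the Ruelle-Perron-Frobenius theorem and bounded distortion \cite{PU10}.

The second consists of the local diffeomorphisms that are uniformly expanding outside a region covered by fewer than $\deg f$ domains of injectivity, and for which $\|Df^{-1}\|$ exceeds $1$ only slightly in that region. These form $C^1$-open sets, which contain deformations of expanding maps as in \cite{OV08,Var08}. For potentials with small oscillation and small H\"older constant, Castro and Varandas~\cite{CV13} proved that the transfer operator has a spectral gap on H\"older functions. Its leading eigenfunction is positive, and the equilibrium state is this function times the conformal measure. Together with $\sup\phi<\log\deg f+\inf\phi\le P$, this gives (H1), (H2) and (H4) with $U=M$. By \cite{VV10}, the orbits that spend more than a certain fraction of their first $n$ iterates in the non-expanding region have exponentially small measure, which gives (H3).

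\subsection{Statement of the main results}

Let $\mu$ be a regular equilibrium state. Denote by $s_1(k,x)\le\dots\le s_d(k,x)$ the logarithms of the singular values of $Df^k(x)$, and by $0<\chi_1\le\dots\le\chi_d$ the Lyapunov exponents. Define
\begin{equation}\label{e.Xi}
\Xi(x,t)=\min_{k\ge0}\Big\{kP-S_k\phi(x)+\sum_{i=1}^d\big(t-s_i(k,x)\big)^+\Big\}.
\end{equation}

\begin{maintheorem}\label{t.A}
The following holds for almost every map $f$, every $\phi\in\cP$ and every regular equilibrium state $\mu$ for $\phi$. For $\mu$-almost every $x$ and every $\vep>0$, as $t=|\log r|\to\infty$,
$$
-\log\mu(B(x,r))=\Xi(x,t)+O(t^\vep)
\quad\text{and}\quad
\log\tau_r(x)=\Xi(x,t)+O(t^\vep).
$$
\end{maintheorem}

Let $\chi:[0,d]\to\R$ be the piecewise affine function with $\chi(j)=\chi_1+\dots+\chi_j$ at the integers. By (H1) and Ruelle's inequality, $0<h\le\chi(d)$. The \emph{Lyapunov dimension} of $\mu$ is the number $D\in(0,d]$ such that $\chi(D)=h$.

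\begin{maincorollary}\label{c.dim}
For $f$, $\phi$ and $\mu$ as in Theorem~\ref{t.A}, and $\mu$-almost every $x$,
$$
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=\lim_{r\to0}\frac{\log\tau_r(x)}{|\log r|}=D .
$$
\end{maincorollary}

To get fluctuations from \eqref{e.Xi} we need a limit theorem for the singular values. Convergence in distribution always refers to the measure $\mu$.

\begin{maintheorem}\label{t.B}
For almost every map $f$, every $\phi\in\cP$ and every regular equilibrium state $\mu$ for $\phi$, put
$$
Y_k=\Big(S_k\phi-k\int\phi\,d\mu,\ s_1(k,\cdot)-k\chi_1,\ \dots,\ s_d(k,\cdot)-k\chi_d\Big).
$$
Then the processes $u\mapsto n^{-1/2}Y_{\lfloor un\rfloor}$ converge in distribution, for the uniform topology on bounded intervals, to a Brownian motion in $\R^{d+1}$. Its covariance matrix, which may be degenerate, is $\lim_n\frac1n\int Y_n\otimes Y_n\,d\mu$.
\end{maintheorem}

For integer $j$ let
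$$
X^j_k(x)=\log\|\wedge^jDf^k(x)^{-1}\|=-\sum_{i\le j}s_i(k,x),
$$
and define $X^q_k$ for real $q\in[0,d]$ by affine interpolation. Since $\chi(D)=h$, the function
$$
Z_k=kP-S_k\phi+X_k^D
$$
is a linear combination of the coordinates of $Y_k$. So $\sigma^2=\lim_n\frac1n\int Z_n^2\,d\mu$ exists. With the convention $1/\chi_{d+1}=0$, let
$$
I=\big[\,1/\chi_{\lfloor D\rfloor+1},\ 1/\chi_{\lceil D\rceil}\,\big].
$$
This interval is a single point when $D$ is not an integer.

\begin{maintheorem}\label{t.C}
For almost every map $f$, every $\phi\in\cP$ and every regular equilibrium state $\mu$ for $\phi$, both
$$
\frac{\log\tau_r(x)-D|\log r|}{\sqrt{|\log r|}}
\qquad\text{and}\qquad
\frac{-\log\mu(B(x,r))-D|\log r|}{\sqrt{|\log r|}}
$$
converge in distribution, as $r\to0$, to $\sigma\min_{u\in I}W(u)$, where $W$ is a standard Brownian motion. Explicitly:
\begin{enumerate}
\item if $D$ is not an integer, the limit is $\cN(0,\sigma^2/\chi_{\lceil D\rceil})$;
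\item if $D$ is an integer, the limit is the law of
$$
\sigma\Big(\chi_{D+1}^{-1/2}\,G_1-\big(\chi_D^{-1}-\chi_{D+1}^{-1}\big)^{1/2}\,|G_2|\Big),
$$
where $G_1,G_2$ are independent standard Gaussian variables.
\end{enumerate}
\end{maintheorem}

In Subsection~\ref{ss.examples} we check that both cases occur with $\sigma>0$, and with a non-Gaussian limit in the second one.

\begin{remark}\label{r.product}
Take $f(x,y)=(2x,3y)$ and a smooth potential that depends only on $x$ and is not cohomologous to a constant. Then $\mu=\mu_1\times\Leb$, where $\mu_1$ has entropy $\log2-\kappa$ for some $\kappa>0$. The dimension of $\mu$ is $2-\kappa/\log2$, whereas $D=2-\kappa/\log3$. So Theorems~\ref{t.A} and~\ref{t.C} do not hold for every map.
\end{remark}

\section{Preliminaries}\label{s.prelim}

\subsection{Constants and scales}

Fix $f_0$ and write $f=f_\omega$ and $x_a=f^a(x)$. By \emph{data} we mean a rational $\vep\in(0,1/20)$, a finite union $U$ of balls with rational centers and radii, and an integer $R\ge2$ that bounds the Lipschitz constants of $f_\omega$ and $Df_\omega$ for all $\omega$. Given the data, set $c=1/R$, choose an integer $m>3d/\vep$, and put
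$$
\cK=\{\beta\phi_0+u:\ |\beta|\le R,\ \|u\|_{C^m}\le R\}.
$$
A triple $(f,\phi,\mu)$ is \emph{adapted} to the data if $\psi\in\cK$, if $\|Df^{-1}\|\le R$ on $U$, and if (H1)--(H4) hold with this $U$, this $c$, and $C=R$. Condition (H2) persists when $U$ is reduced. Hence, for every $\vep$, each triple in our theorems is adapted to some $U$ and $R$. There are countably many data, so we may fix them and consider adapted triples only.

Throughout, $n$ is a large integer and
$$
N=n^2,\qquad L=n^3,\qquad \ell=n^\vep,\qquad \rho=e^{-\ell^6},\qquad r=e^{-n}.
$$
The letters $C$ and $c'$ denote positive constants independent of $n$ and of the points considered. In statements that do not involve $\mu$, these constants and the threshold for $n$ depend only on the data. We write
$$
B_k(x,\delta)=\{y:\dist(y_a,x_a)\le\delta\text{ for }0\le a<k\},\qquad X^j(a,b)=X^j_{b-a}(x_a).
$$
The functions in $\cK$ are uniformly H\"older. So their Birkhoff sums of length at most $L$ differ by at most $1$ along two orbits that stay $e^{-\ell}$-close.

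\begin{definition}
Let $\kappa\in\{1,2\}$. A point $x\in U_L$ is \emph{$\kappa$-good} if
\begin{itemize}
\item[(G1)] $\dist(x_a,x_b)\ge e^{-\kappa\ell^2}$ for $0\le a<b\le L$;
\item[(G2)] $X^1(a,b)\le\kappa\ell^2-c(b-a)$ for $0\le a\le b\le L$;
\item[(G3)] $X^j(a,b)+X^j(b,k)-X^j(a,k)\le\kappa\ell^5$ for $0\le a\le b\le k\le N$ and $1\le j\le d$.
\end{itemize}
\end{definition}

We refer to the left hand side of (G3) as a \emph{defect}. It is always non-negative.

\subsection{Geometry of inverse branches}

In this subsection we only assume that $\|Df^{-1}\|\le R$ on $U$.

\begin{lemma}\label{l.products}
Let $B_a,\tilde B_a$, $0\le a<k$, be matrices with $\|\tilde B_a-B_a\|\le\delta$. Suppose that $\|B_a\cdots B_{b-1}\|\le p(a,b)$ for $0\le a\le b\le k$, and that $p(a,b)\,p(b+1,b')\le K\,p(a,b')$ for $a\le b<b'$. If $kK\delta\le1/3$, then
$$
\|\tilde B_a\cdots\tilde B_{b-1}-B_a\cdots B_{b-1}\|\le\tfrac12\,p(a,b).
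$$
\end{lemma}

\begin{proof}
Expand the product. A term containing $q$ of the differences $\tilde B_a-B_a$ has norm at most $(K\delta)^qp(a,b)$. There are at most $\binom kq$ such terms, and $e^{1/3}-1<1/2$.
\end{proof}

\begin{lemma}\label{l.branch}
Let $x\in U_L$ satisfy {\rm(G2)} with $\kappa=2$, and let $k\le L$. There is an inverse branch $g$ of $f^k$ on $B(x_k,e^{-\ell^3/2})$ with $g(x_k)=x$ and
$$
\dist(f^ag(z),x_a)\le2e^{2\ell^2-c(k-a)}\dist(z,x_k),\qquad 0\le a\le k .
$$
Moreover, $y=g(y_k)$ for every $y\in B_k(x,2\rho)$.
\end{lemma}

\begin{proof}
The map $f$ is injective on a ball of uniform size around $x_a$. Its inverse is defined on a ball of uniform size around $x_{a+1}$, and has a uniformly Lipschitz derivative. We pull $z$ back by these local inverses, by downward induction on $a$.

If the estimate holds at all times larger than $a$, the next pull-back is defined. Its displacement from $x_a$ is $\tilde B_a\cdots\tilde B_{k-1}(z-x_k)$, where $\tilde B_b$ is an average of derivatives of the local inverse. This matrix is within $Ce^{2\ell^2-\ell^3/2}$ of $B_b=Df(x_b)^{-1}$. Lemma~\ref{l.products}, with $p(a,b)=e^{2\ell^2-c(b-a)}$ and $K=e^{2\ell^2+c}$, gives the estimate at time $a$. The last assertion follows from local injectivity.
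\end{proof}

For $0<\delta<1/4$ define
$$
V_k(x,\delta)=\Leb\big(f^k(B(x,\delta)\cap B_k(x,\rho))\big),\qquad
\pi_k(x,\delta)=\prod_{i=1}^d\min\{1,\delta e^{s_i(k,x)}\}.
$$
The next lemma shows that at good points nonlinearity has little effect on this volume.

\begin{lemma}\label{l.volume}
If $x$ is $2$-good and $1\le k\le N$, then
$$
e^{-\ell^7}\pi_k(x,\delta)\le V_k(x,\delta)\le C\pi_k(x,\delta).
$$
\end{lemma}

\begin{proof}
Let $g$ be the branch of Lemma~\ref{l.branch}, restricted to the closed ball $\Delta$ of radius $R\rho$ around $x_k$. This ball contains $f^k(B_k(x,\rho))$. Choose orthonormal coordinates centered at $x_k$ and at $x$ in which $Dg(0)$ is diagonal, with entries $\alpha_i=e^{-s_i(k,x)}$ in decreasing order.

For $z,\tilde z\in\Delta$ we have $g(z)-g(\tilde z)=S(z-\tilde z)$, where $S=\tilde B_0\cdots\tilde B_{k-1}$ and $\tilde B_a$ is within $Ce^{2\ell^2}\rho$ of $B_a=Df(x_a)^{-1}$. The matrices $Dg(z)$ have the same form. Apply Lemma~\ref{l.products} to the exterior powers $\wedge^qB_a$, with $p(a,b)=e^{X^q(a,b)}$. By (G3) we may take $K=Ce^{2\ell^5}$, and $NKe^{2\ell^2}\rho\to0$. We conclude that, for every $q$:
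\begin{equation}\label{e.minors}
\begin{gathered}
\text{all $q\times q$ minors of $S$ have modulus at most $2\alpha_1\cdots\alpha_q$,}\\
\text{and the leading one is at least $\tfrac12\alpha_1\cdots\alpha_q$.}
\end{gathered}
\end{equation}

Let $j$ be the number of $\alpha_i$ that exceed $\delta$, so that $\pi_k(x,\delta)=\delta^j/(\alpha_1\cdots\alpha_j)$. Split vectors as $z=(z',z'')\in\R^j\times\R^{d-j}$, and split $S$ into blocks accordingly. Empty blocks are ignored. Put $H(z)=(g(z)',z'')$. By \eqref{e.minors}, $H$ is injective on $\Delta$ and its Jacobian lies between $\frac12\alpha_1\cdots\alpha_j$ and $2\alpha_1\cdots\alpha_j$. It sends $\{z\in\Delta:|g(z)|\le\delta\}$ into a set of volume at most $C\delta^j$. This gives the upper bound.

For the lower bound, Cramer's rule and \eqref{e.minors} yield
$$
\|S_{11}^{-1}\|\le C/\alpha_j\le C/\delta,\qquad
\|S_{11}^{-1}S_{12}\|+\|S_{21}S_{11}^{-1}\|\le C,
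$$
$$
\|S_{22}-S_{21}S_{11}^{-1}S_{12}\|\le C\alpha_{j+1}\le C\delta .
$$
Indeed, up to sign, the entries of these matrices are minors of $S$ of order $j-1$, $j$ and $j+1$ respectively, divided by $\det S_{11}$. Let $E=\{|w'|\le\rho^2\delta\}\times\{|z''|\le\rho^2\}$. Suppose that $z\in\Delta$ and $H(z)=(w',z'')\in E$, and write $g(z)=Sz$. Then
$$
z'=S_{11}^{-1}w'-S_{11}^{-1}S_{12}z'',\qquad
g(z)''=S_{21}S_{11}^{-1}w'+(S_{22}-S_{21}S_{11}^{-1}S_{12})z'' .
$$
So $|z|\le C\rho^2$ and $|g(z)|\le C\rho^2\delta<\delta$. By Lemma~\ref{l.branch}, $g(z)\in B_k(x,\rho)$.

In particular $H^{-1}(E)$ does not meet the boundary of $\Delta$. Since $H$ is a local diffeomorphism and $H(0)=0$, the set $H(\Delta)\cap E$ is non-empty, open and closed in $E$. Hence it equals $E$, and
$$
V_k(x,\delta)\ge\Leb(H^{-1}E)\ge C^{-1}\rho^{2d}\pi_k(x,\delta). \qedhere
$$
\end{proof}

\subsection{Slow recurrence}

Now let $(f,\phi,\mu)$ be adapted. Given $\delta>0$, partition $M$ into at most $C\delta^{-d}$ equal cubes $Q$ of diameter less than $\delta$, and let $Q^*$ be the $\delta$-neighborhood of $Q$. Then $\sum_Q\mu(Q^*)\le C$. Applying (H4) to a $C/\delta$-Lipschitz function between $1_Q$ and $1_{Q^*}$, we get
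\begin{equation}\label{e.mix}
\mu(Q\cap f^{-q}Q^*)\le\mu(Q^*)^2+C\delta^{-1}e^{-cq}.
\end{equation}

\begin{lemma}\label{l.G12}
Let $\cG^0_n$ be the set of points of $\Lambda$ satisfying {\rm(G1)} and {\rm(G2)} with $\kappa=1$. Then $\mu(\cG_n^0)\ge1-e^{-c'\ell}$.
\end{lemma}

\begin{proof}
Condition (G2) is automatic when $b-a\le\ell^{3/2}$. For the other pairs $(a,b)$, by (H3) and invariance, it fails on a set of total measure at most $CL^2e^{-c\ell^{3/2}}$.

By local injectivity, $f^k$ is injective on $\Lambda\cap B(z,\delta)$ as long as $R^k\delta$ is below a fixed constant. So (H1) gives $\mu(B(z,\delta))\le C\delta^\gamma$ for some $\gamma>0$ and all $z$ and $\delta$. Summing \eqref{e.mix} with $\delta=e^{-\ell}$, we find a constant $C_1$ such that
$$
\mu\{x:\dist(x,x_q)<e^{-\ell}\}\le Ce^{-\gamma\ell}\qquad\text{for all }q\ge C_1\ell .
$$
Suppose that $\dist(x,x_p)<e^{-\ell^2}$ with $1\le p<C_1\ell$. Take a multiple $q$ of $p$ in $[C_1\ell,2C_1\ell]$. Then $\dist(x,x_q)\le qR^qe^{-\ell^2}<e^{-\ell}$. Thus $\mu\{\dist(x,x_p)<e^{-\ell^2}\}\le Ce^{-\gamma\ell}$ for every $p\ge1$. By invariance, (G1) fails on a set of measure at most $CL^2e^{-\gamma\ell}$.
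\end{proof}

\subsection{Comparison with absolutely continuous measures}

Define the weights
$$
w_k(y)=1_{U_k}(y)\,e^{S_k\psi(y)}\,|\det Df^k(y)| .
$$
They satisfy $w_{a+b}(y)=w_a(y)w_b(y_a)$. By (H2) and a change of variables,
\begin{equation}\label{e.mass}
\int w_k(y)\,dy\le R .
\end{equation}
The weight $w_L$ depends on a finite piece of orbit only. This makes it much easier than $\mu$ to follow under a perturbation of $f$.

\begin{lemma}\label{l.cells}
There are Borel sets $\cC(x)\ni x$, for $x\in\cG^0_n$, any two of which are equal or disjoint, such that
$$
\mu(\cC(x))\le Ce^{d\ell^3}\int_{\cC(x)}w_L(y)\,dy .
$$
Every $y\in\cC(x)$ belongs to $U_L$ and satisfies {\rm(G1)} and {\rm(G2)} with $\kappa=2$. Moreover, $\dist(y_a,x_a)\le e^{-cL/2}$ for $a\le N$, and the numbers $X^j(a,b)$ with $b\le N$, computed at $x$ and at $y$, differ by at most $1$.
\end{lemma}

\begin{proof}
Partition $M$ into equal cubes of side comparable to $e^{-\ell^3}$. Let $Q$ be the cube containing $x_L$, and let $\cC(x)=g(Q)$, where $g$ is the branch of Lemma~\ref{l.branch} with $k=L$. Two such branches on the connected set $Q$ that agree at one point coincide. So the sets $\cC(x)$ are equal or disjoint.

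By Lemma~\ref{l.branch}, the orbit of $y\in\cC(x)$ stays $e^{-\ell^3/2}$-close to that of $x$ up to time $L$, and $e^{-cL/2}$-close up to time $N$. This gives $y\in U_L$ and (G1). Together with Lemma~\ref{l.products} it gives (G2). Products of at most $N$ of the matrices $\wedge^jDf^{-1}$ have norm at least $C^{-N}$, and they differ by at most $C^Ne^{-cL/2}$ between the two orbits. This gives the statement about $X^j$.

Finally, $\mu(\cC(x))\le Ce^{S_L\psi(x)}$ by (H1), while $\int_{\cC(x)}w_L\ge e^{S_L\psi(x)-1}\Leb(Q)$.
\end{proof}

\begin{lemma}\label{l.ratio}
For every finite measure $\nu$ on $M$ and every $\delta>0$,
$$
\int\frac{\nu(B(x,\delta))}{\mu(B(x,\delta))}\,d\mu(x)\le C\nu(M),
$$
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
The integral equals $\int\int_{B(y,\delta)}\mu(B(x,\delta))^{-1}d\mu(x)\,d\nu(y)$. Split $B(y,\delta)$ into $C$ sets of diameter less than $\delta$. Each of them contributes at most $1$ to the inner integral.
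\end{proof}

\section{Random perturbations}\label{s.random}

\subsection{Resampling one visit}

The ball of radius $R$ in $C^m(M)$ has a $\delta$-net, for the supremum norm, of cardinality at most $\exp(C\delta^{-d/m})$; see \cite{KT59}. Since $m>3d/\vep$, there is a $1/L$-dense subset $\cN_n\subset\cK$ with
$$
\#\cN_n\le e^{\ell}.
$$
For $\vartheta\in\cN_n$, let $w^\vartheta_k$ be the weights of $f_\omega$ with $\vartheta$ in place of $\psi$, and put
$$
\Omega(\vartheta)=\Big\{\omega:\ \|Df_\omega^{-1}\|\le R\text{ on }U,\ \text{ and }\int w_k^\vartheta\le3R\text{ for all }k\le L\Big\}.
$$
Suppose that $(f_\omega,\phi,\mu)$ is adapted and $\|\psi-\vartheta\|_\infty\le1/L$. Then $w_k^\vartheta$ and $w_k$ agree up to a factor $e$ for $k\le L$, and $\omega\in\Omega(\vartheta)$ by \eqref{e.mass}. So estimates for the elements of $\cN_n$ will apply to all potentials at once.

Fix $\vartheta\in\cN_n$ and an index $i=(j,z)$. Freeze all the coordinates of $\omega$ except $\omega_i$, and denote by $\mathbb E_i$ the expectation over $\omega_i$. Outside $T_i^*$, neither $f$ nor $Df$ depends on $\omega_i$. Hence
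$$
\bar w_k(y)=w_k^\vartheta(y)\,1\{y_a\notin T_i^*\text{ for }0\le a<k\}
$$
does not depend on $\omega_i$, and neither does the orbit $y_0,\dots,y_k$ of a point with $\bar w_k(y)>0$. If some value of $\omega_i$ gives $\omega\in\Omega(\vartheta)$, then
\begin{equation}\label{e.barmass}
\int\bar w_k\le3R\qquad\text{for all }k\le L .
\end{equation}
If no value does, all the expectations below vanish. For $b<L$, consider the orbits that visit the support of the perturbation exactly once, at time $b$:
$$
E_{i,b}=\{y:\ y_b\in T_i,\ \text{ and } y_a\notin T_i^*\text{ for }0\le a\le L,\ a\ne b\}.
$$

\begin{lemma}\label{l.resample}
Let $\Psi(y,y',G)\ge0$ be a measurable function on $M\times M\times\R^{d\times d}$ that does not depend on $\omega_i$. Then
\begin{multline*}
\mathbb E_i\int_{E_{i,b}}\Psi\big(y,y_{b+1},Df(y_b)\big)\,w^\vartheta_L(y)\,dy\\
\le Ce^{(d+d^2)j^2}\iiint_{\|G\|\le R}\Psi(y,y',G)\,\bar w_b(y)\,\bar w_{L-b-1}(y')\,dG\,dy'\,dy .
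\end{multline*}
\end{lemma}

\begin{proof}
On $E_{i,b}$ we have $w_L^\vartheta(y)\le C\bar w_b(y)\bar w_{L-b-1}(y_{b+1})$. Fix $y$ with $\bar w_b(y)>0$ and $y_b\in T_i$; these conditions do not involve $\omega_i$. Let $\bar f$ be the map obtained by setting $\omega_i=0$. Then
$$
y_{b+1}=\bar f(y_b)+e^{-j^2}\big(v_i+A_i(y_b-z)\big),\qquad Df(y_b)=D\bar f(y_b)+e^{-j^2}A_i .
$$
So $\omega_i\mapsto(y_{b+1},Df(y_b))$ is injective and affine, with Jacobian $e^{-(d+d^2)j^2}$. Change variables and integrate over $y$.
\end{proof}

\subsection{Almost additivity of the singular values}

Denote by $\cG_n$ the set of $1$-good points of $\Lambda$.

\begin{proposition}\label{p.good}
For almost every $\omega$ and every adapted triple $(f_\omega,\phi,\mu)$, we have $\mu(\cG_n)\ge1-e^{-c'\ell}$ for all large $n$.
\end{proposition}

\begin{proof}
Let $F$ be the set of $y\in U_L$ that satisfy (G1) with $\kappa=2$ and have some defect larger than $\ell^5/2$. We claim that
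\begin{equation}\label{e.F}
\mathbb E\Big[1_{\Omega(\vartheta)}\int_Fw_L^\vartheta\Big]\le e^{-2\ell^4}\qquad\text{for every }\vartheta\in\cN_n .
\end{equation}
Take the first level $j$ at which the cubes $T_i^*$ have diameter less than $e^{-2\ell^2}$. Then $j\le C\ell^2$, and there are at most $e^{C\ell^2}$ indices at this level.

Let $y\in F$. There are $q$ and $a\le b<k\le N$ with $X^q(a,b)+X^q(b,k)-X^q(a,k)>\ell^5/2$. Here $q<d$, because $X^d$ is additive. Choose $i$ of level $j$ with $y_b\in T_i$. By (G1), $y\in E_{i,b}$. Put
$$
B_1=Df^{b-a}(y_a)^{-1},\qquad G=Df(y_b),\qquad B_2=Df^{k-b-1}(y_{b+1})^{-1}.
$$
The matrices $B_1$ and $B_2$ are functions of $y$ and $y'=y_{b+1}$ respectively, and these functions do not involve $\omega_i$. Since $X^q(b,k)\le X^q(b+1,k)+C$, we have
\begin{equation}\label{e.cancel}
\|\wedge^q(B_1G^{-1}B_2)\|\le Ce^{-\ell^5/2}\,\|\wedge^qB_1\|\,\|\wedge^qB_2\| .
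\end{equation}

We bound the volume of the set of matrices $G$, $\|G\|\le R$, satisfying \eqref{e.cancel} for given $B_1,B_2$. By the singular value decomposition there are orthogonal matrices $O_1,O_2$, depending only on $B_1,B_2$, such that
$$
\|\wedge^q(B_1G^{-1}B_2)\|\ge\|\wedge^qB_1\|\,\|\wedge^qB_2\|\,\big|\text{leading $q\times q$ minor of }O_1G^{-1}O_2\big| .
$$
By Jacobi's identity, the last factor is the modulus of the complementary minor of $G'=O_2^{-1}GO_1^{-1}$, divided by $|\det G|\le R^d$. So \eqref{e.cancel} forces that minor of $G'$ to have modulus at most $Ce^{-\ell^5/2}$. The minor is a fixed non-zero polynomial of degree less than $d$, and $G\mapsto G'$ is an isometry. Hence the volume in question is at most $Ce^{-\ell^5/(2d)}$.

Apply Lemma~\ref{l.resample} to the indicator function of \eqref{e.cancel}, use \eqref{e.barmass}, and sum over $q,a,b,k,i$. The left hand side of \eqref{e.F} is at most $e^{C\ell^4-\ell^5/(2d)}$. This proves the claim.

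By Markov's inequality and the Borel-Cantelli lemma, almost surely the following holds for all large $n$: $\int_Fw_L^\vartheta\le e^{-\ell^4}$ for every $\vartheta\in\cN_n$ with $\omega\in\Omega(\vartheta)$. Given an adapted triple, choose $\vartheta$ within $1/L$ of $\psi$. If $x\in\cG_n^0\setminus\cG_n$, then $\cC(x)\subset F$ by Lemma~\ref{l.cells}. Therefore $\mu(\cG_n^0\setminus\cG_n)\le Ce^{d\ell^3-\ell^4}$, and Lemma~\ref{l.G12} finishes the proof.
\end{proof}

\subsection{Pairs of nearby points}

Recall that $r=e^{-n}$, and put
$$
\Theta(x)=\max_{1\le k\le N}e^{S_k\psi(x)}\pi_k(x,r).
$$
We write $\Theta^\vartheta$ for the same function with $\vartheta$ in place of $\psi$. The term $k=1$ shows that $\Theta\ge C^{-1}r^d$ on $\Lambda$. In \eqref{e.Xi} with $t=n$, the terms $k=0$ and $k=1$ differ by $O(1)$, and by (H1) the terms $k>N$ are larger than both. Therefore
\begin{equation}\label{e.Theta}
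-\log\Theta(x)=\Xi(x,n)+O(1),\qquad x\in\Lambda .
\end{equation}

\begin{proposition}\label{p.pairs}
For almost every $\omega$ and every adapted triple $(f_\omega,\phi,\mu)$, we have, for all large $n$,
$$
\int_{\cG_n}\frac{\mu(\cG_n\cap B(x,r))}{\Theta(x)}\,d\mu(x)\le e^{2\ell^{13}} .
$$
\end{proposition}

\begin{proof}
Let $\Pi$ be the set of pairs $(x,y)$ of $2$-good points with $y\in B(x,2r)\setminus B_N(x,\rho)$, and let
$$
J(\vartheta)=\iint_\Pi\frac{w_L^\vartheta(x)\,w^\vartheta_L(y)}{\Theta^\vartheta(x)}\,dy\,dx .
$$
We claim that
\begin{equation}\label{e.J}
\mathbb E\big[1_{\Omega(\vartheta)}J(\vartheta)\big]\le e^{C\ell^{12}}\qquad\text{for every }\vartheta\in\cN_n .
\end{equation}
Take the first level $j$ at which the cubes $T_i^*$ have diameter less than $\rho$. Then $j\le C\ell^6$, and there are at most $e^{C\ell^6}$ indices at this level.

Let $(x,y)\in\Pi$, and let $k$ be the first time at which $\dist(x_k,y_k)>\rho$. Then $1\le k<N$, $y\in B_k(x,\rho)$ and $\dist(x_k,y_k)\le R\rho$. Choose $i$ of level $j$ with $y_k\in T_i$. By (G1), $y\in E_{i,k}$.

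The orbit of $x$ does not meet $T_i^*$ up to time $L$. Indeed, $x_k\notin T_i^*$ because $\dist(x_k,y_k)>\rho$. Also $T_i^*\subset B(x_k,(R+1)\rho)$, and by (G1) this ball contains no other $x_a$. Let $F_i$ be the set of $2$-good points whose orbits avoid $T_i^*$ up to time $L$. We have shown that
$$
J(\vartheta)\le\sum_{k,i}\int_{F_i}\frac{\bar w_L(x)}{\Theta^\vartheta(x)}
\int_{E_{i,k}}1\{y\in B(x,2r)\cap B_k(x,\rho)\}\,w_L^\vartheta(y)\,dy\,dx .
$$

Fix $k$, $i$ and the coordinates other than $\omega_i$. The set $F_i$ and the restriction of $\Theta^\vartheta$ to it do not depend on $\omega_i$. Neither does the indicator function above, when $x\in F_i$ and $\bar w_k(y)>0$. By Lemma~\ref{l.resample} and \eqref{e.barmass}, the expectation $\mathbb E_i$ of the inner integral is at most
$$
e^{C\ell^{12}}\int_{B(x,2r)\cap B_k(x,\rho)}\bar w_k(y)\,dy
\le e^{C\ell^{12}}\,e^{S_k\vartheta(x)+1}\,V_k(x,2r)\le e^{C\ell^{12}}\,\Theta^\vartheta(x).
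$$
Here $V_k$ is computed for any one value of $\omega_i$ with $\omega\in\Omega(\vartheta)$, and the last step is Lemma~\ref{l.volume}. Integrating over $x$ with \eqref{e.barmass} and summing over $k$ and $i$, we obtain \eqref{e.J}.

As before, almost surely the following holds for all large $n$: $J(\vartheta)\le e^{\ell^{13}}$ for every $\vartheta\in\cN_n$ with $\omega\in\Omega(\vartheta)$. Given an adapted triple, choose $\vartheta$ within $1/L$ of $\psi$. Let $x,y\in\cG_n$ with $y\in B(x,r)\setminus B_N(x,2\rho)$. By Lemma~\ref{l.cells}, $\cC(x)\times\cC(y)\subset\Pi$, and $\Theta^\vartheta$ and $\Theta$ are constant and equal on $\cC(x)$ up to a bounded factor. Such pairs therefore contribute at most $Ce^{2d\ell^3}J(\vartheta)$ to the integral in the statement.

For the remaining pairs, $f^N$ is injective on $B_N(x,2\rho)$, so (H1) gives
$$
\mu(B_N(x,2\rho))\le Ce^{-cN}\le\Theta(x).
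$$
They contribute at most $1$.
\end{proof}

\section{Measure of balls and return times}\label{s.balls}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Fix $\omega$ for which Propositions~\ref{p.good} and~\ref{p.pairs} hold for all data, and fix an adapted triple. A statement about $x$ is said to hold \emph{with high probability} if it fails on a set of measure at most $Ce^{-c'\ell}$. These bounds are summable in $n$. So such a statement holds, at almost every $x$, for all large $n$.

\smallskip\noindent\emph{Upper bound for the measure.}
By Propositions~\ref{p.good} and~\ref{p.pairs} and Markov's inequality, with high probability $\mu(\cG_n\cap B(x,r))\le e^{3\ell^{13}}\Theta(x)$. Apply Lemma~\ref{l.ratio} to the restriction of $\mu$ to the complement of $\cG_n$. With high probability $\cG_n$ carries at least half of the measure of $B(x,r)$. Hence
$$
\mu(B(x,r))\le2e^{3\ell^{13}}\Theta(x).
$$

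\smallskip\noindent\emph{Lower bound for the measure.}
Apply Lemma~\ref{l.ratio} to $\nu=\sum_{k=1}^Nw_k\,\Leb$, whose mass is at most $RN$. With high probability $\mu(B(x,r))\ge e^{-\ell}\nu(B(x,r))$. If $x\in\cG_n$, then $B_k(x,\rho)\subset U_k$, and Lemma~\ref{l.volume} gives
$$
\nu(B(x,r))\ge\max_{1\le k\le N}e^{S_k\psi(x)-1}V_k(x,r)\ge e^{-\ell^7-1}\Theta(x).
$$

By \eqref{e.Theta}, for almost every $x$,
\begin{equation}\label{e.ball}
-\log\mu(B(x,e^{-n}))=\Xi(x,n)+O(n^{13\vep}).
\end{equation}
The measure of a ball is monotone in the radius, and $|\Xi(x,t)-\Xi(x,t')|\le d|t-t'|$. So \eqref{e.ball} extends to all radii. As $\vep$ is arbitrary, the first assertion follows.

\smallskip\noindent\emph{Return times.}
Use the cubes $Q$ of \eqref{e.mix} with $\delta=r$. If $x\in Q$, then
$$
Q\subset B(x,r)\subset Q^*\subset B(x,2r).
$$
By Kac's lemma, the points of $Q$ whose return time to $Q$ exceeds $e^\ell/\mu(Q)$ have measure at most $e^{-\ell}\mu(Q)$. The cubes with $\mu(Q)<e^{-\ell}\mu(Q^*)$ have total measure at most $Ce^{-\ell}$. So, with high probability,
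$$
\tau_r(x)\le e^{2\ell}/\mu(B(x,r)).
$$
In the other direction, (G1) gives $\tau_r(x)>N$ on $\cG_n$. Summing \eqref{e.mix} over $N<q\le e^{-\ell}/\mu(Q^*)$ and over all $Q$, we get at most $Ce^{-\ell}+Cr^{-d-1}e^{-cN}$. So, with high probability,
$$
\tau_r(x)\ge e^{-\ell}/\mu(B(x,2r)).
$$
The second assertion now follows from the first one and the monotonicity of $\tau_r$ in $r$.
\end{proof}

\section{Fluctuations of the return times}\label{s.fluct}

\subsection{Invariance principle}

We recall Gordin's method \cite{Gor69}. Let $g$ be an ergodic transformation of $(M,\mu)$, and let $\cL_g$ be the adjoint of $v\mapsto v\circ g$ in $L^2(\mu)$. Let $u$ be a vector valued function with zero mean and
$$
\Gamma_g(u)=\sum_{p\ge0}\|\cL_g^pu\|_2<\infty .
$$
With $v=\sum_{p\ge1}\cL_g^pu$, the function $u+v-v\circ g$ lies in the kernel of $\cL_g$. It therefore generates a sequence of reverse martingale differences. By Doob's inequality,
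\begin{equation}\label{e.doob}
\Big\|\max_{k\le K}\Big|\sum_{a<k}u\circ g^a\Big|\Big\|_2\le C\sqrt K\,\Gamma_g(u).
\end{equation}
Moreover, the Birkhoff sums of $u$ satisfy the weak invariance principle, with convergence of the covariance matrices (see e.g.\ \cite{KM16}).

By (H4), all iterates of $f$ are ergodic, and every Lipschitz function $u$ with zero mean satisfies
\begin{equation}\label{e.L2}
\|\cL_f^pu\|_2\le\big(\|\cL_f^pu\|_1\|u\|_\infty\big)^{1/2}\le Ce^{-cp/2}\|u\|_{\rm Lip}.
\end{equation}
By mollification, exponential decay also holds for H\"older functions.

\begin{proof}[Proof of Theorem~\ref{t.B}]
Up to a linear change of coordinates, $Y_k$ is equal to $H_k-k\bar H$, where
$$
H_k=(S_k\phi,X_k^1,\dots,X_k^d),\qquad \bar H=\lim_k\frac1k\int H_k\,d\mu .
$$
Let $\Delta_n$ be the largest defect over $0\le a\le b\le k\le n$ and $1\le j\le d$. It is at most $Cn$ on $\Lambda$, and at most $\ell^5$ on $\cG_n$. Proposition~\ref{p.good} with $\vep=1/50$ gives
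$$
\|\Delta_n\|_2\le Cn^{1/10}.
$$
For $m\ge0$ put
$$
\delta_m=H_{2^{m+1}}-H_{2^m}-H_{2^m}\circ f^{2^m},\qquad \tilde\delta_m=\delta_m-\int\delta_m\,d\mu .
$$
The first coordinate of $\delta_m$ vanishes, and $\|\delta_m\|_2\le C2^{m/10}$. Since $f$ is $C^2$, the restriction of $\delta_m$ to $\Lambda$ has Lipschitz norm at most $C^{2^m}$, and we extend it to $M$ with a bound of the same form. Let $g_m=f^{2^{m+1}}$. By \eqref{e.L2},
$$
\|\cL_{g_m}^p\tilde\delta_m\|_2\le\min\big\{C2^{m/10},\,(Ce^{-cp})^{2^m}\big\}.
$$
The second bound is at most $2^{-p}$ once $p$ exceeds a constant independent of $m$. Hence $\Gamma_{g_m}(\tilde\delta_m)\le C2^{m/10}$.

Fix $q=2^{m_0}$. For $k\le n$, split $[0,k)$ into the dyadic intervals given by the binary expansion of $k$, in order of decreasing length. Then split each of them repeatedly into halves, down to length $q$. This gives
$$
H_k=\sum_{a<\lfloor k/q\rfloor}H_q\circ f^{aq}
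+\sum_{m\ge m_0}\ \sum_{a<\lfloor k/2^{m+1}\rfloor}\delta_m\circ g_m^a+O(q+\Delta_n\log n).
$$
We also have $\bar H=q^{-1}\int H_q\,d\mu+\sum_{m\ge m_0}2^{-m-1}\int\delta_m\,d\mu$. So the mean of the two sums differs from $k\bar H$ by at most
$$
Cq+C\sum_m\min\{1,k2^{-m}\}\,2^{m/10}\le C(q+n^{1/10}).
$$
By \eqref{e.doob}, the maximum over $k\le n$ of the centered double sum has $L^2$ norm at most
$$
C\sum_{m\ge m_0}(n2^{-m})^{1/2}\,2^{m/10}\le C\sqrt n\,q^{-2/5}.
$$
Writing $\tilde H_q=H_q-\int H_q\,d\mu$, we conclude that
\begin{equation}\label{e.approx}
\limsup_{n\to\infty}\frac1{\sqrt n}\Big\|\max_{k\le n}\Big|H_k-k\bar H-\sum_{a<\lfloor k/q\rfloor}\tilde H_q\circ f^{aq}\Big|\Big\|_2\le Cq^{-2/5}.
\end{equation}

For each $q$ the function $\tilde H_q$ is H\"older. So the sums in \eqref{e.approx} satisfy the invariance principle, with some covariance matrix $\Sigma_q$ per unit of $k$. By \eqref{e.approx}, the matrices $\Sigma_q$ converge as $q\to\infty$, and their limit $\Sigma$ is also the limit of the second moment matrices of $n^{-1/2}(H_n-n\bar H)$. The approximation theorem \cite[Theorem~3.2]{Bil99} and \eqref{e.approx} then give the invariance principle for $H_k-k\bar H$, with covariance $\Sigma$.
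\end{proof}

\subsection{The limit laws}

\begin{proof}[Proof of Corollary~\ref{c.dim} and Theorem~\ref{t.C}]
By Theorem~\ref{t.A} it is enough to study $\Xi(x,t)=\min_kF_t(k)$, where
$$
F_t(k)=-S_k\psi+\sum_{i=1}^d(t-s_i(k,x))^+=-S_k\psi+\max_{0\le q\le d}\,(qt+X_k^q).
$$
Taking $q=D$ we get
\begin{equation}\label{e.lower}
F_t(k)\ge Dt+Z_k\qquad\text{for all }k .
\end{equation}

By (H1), every minimizer satisfies $k\le Tt$ for a constant $T$, which we take larger than $1/\chi_1$. By the theorems of Birkhoff and Oseledets, almost everywhere and uniformly in $u\in[0,T]$,
$$
\frac1tF_t(\lfloor ut\rfloor)\longrightarrow F(u)=hu+\max_{0\le q\le d}\big(q-u\chi(q)\big).
$$
Since $\chi(D)=h$, we have $F\ge D$. Equality holds exactly when $q=D$ maximizes the concave function $q-u\chi(q)$, that is, when $u\in I$. Hence $\Xi(x,t)/t\to D$, which proves Corollary~\ref{c.dim}. It also follows that any minimizer $k_t$ satisfies
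\begin{equation}\label{e.kt}
\dist(k_t/t,I)\to0\qquad\text{almost everywhere.}
\end{equation}

Next we show that \eqref{e.lower} is almost an equality at enough times. Put $j=\lfloor D\rfloor$.

Suppose first that $I$ is a single point. Then $j<d$ and $I=\{1/\chi_{j+1}\}$. Let $k'_t$ be the first $k$ with $s_{j+1}(k,x)\ge t$. The increments of $s_{j+1}$ are bounded, so $s_{j+1}(k_t',x)=t+O(1)$, and $k_t'/t\to1/\chi_{j+1}$. As the $s_i$ are ordered,
$$
F_t(k'_t)=-S_{k'_t}\psi+\sum_{i\le j}\big(t-s_i(k'_t,x)\big)+O(1)=Dt+Z_{k'_t}+O(1).
$$

Suppose now that $I$ has non-empty interior, so that $D=j$. Let $I'$ be a compact interval in that interior. For large $t$ and all $k$ with $k/t\in I'$, we have $s_i(k,x)<t$ exactly when $i\le j$. Hence $F_t(k)=Dt+Z_k$ for all these $k$.

By Theorem~\ref{t.B}, the processes $u\mapsto t^{-1/2}Z_{\lfloor ut\rfloor}$ converge in distribution on $[0,T]$ to $\sigma W$, whose paths are continuous. In particular they are asymptotically equicontinuous in probability. Now \eqref{e.lower} and \eqref{e.kt} bound $\Xi$ from below. The two cases above bound it from above, where in the second case we let $I'$ exhaust the interior of $I$. We obtain
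$$
\frac{\Xi(x,t)-Dt}{\sqrt t}-\min_{u\in I}\frac{Z_{\lfloor ut\rfloor}}{\sqrt t}\longrightarrow0\qquad\text{in probability.}
$$
So the limit law is that of $\sigma\min_IW$. If $I=[u_0,u_1]$, the Markov property and the reflection principle show that $\min_IW$ is distributed as $\sqrt{u_0}\,G_1-\sqrt{u_1-u_0}\,|G_2|$. This gives the two explicit formulas.
\end{proof}

\subsection{Both laws occur}\label{ss.examples}

Let $d\ge2$, let $A$ be an expanding linear endomorphism of $M$ whose eigenvalues have distinct moduli, and let $f$ be a $C^2$ map that is $C^1$-close to $A$. Then $f$ is expanding, and it has an invariant H\"older flag of weak bundles $E_1\subset\dots\subset E_d$. The logarithm $\xi_j$ of the Jacobian of $Df|E_j$ is H\"older and uniformly close to a constant, and $X^j_k=-S_k\xi_j+O(1)$.

So $Z_k$ is, up to a bounded error, the Birkhoff sum of $P-\phi-\xi_D$, where $\xi_D$ is defined by affine interpolation. For a Gibbs measure the variance of such sums vanishes only for coboundaries \cite{PU10}. Hence $\sigma>0$ as soon as the averages of $\phi$ on two periodic orbits differ by more than the oscillation of $\xi_D$.

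Now fix a smooth function $u_0$ with a unique maximum at the origin. Let $z_f$ be the continuation of that fixed point of $A$, and take $\phi=\beta u_0(\cdot-z_f)$. As $\beta$ goes from $0$ to $\infty$, the entropy moves continuously from $\log|\det A|$ to $0$. The exponents vary continuously and remain close to those of $A$. Thus $D$ takes every value in $(0,d-1]$.

Since $h\ge\log|\det A|-\beta(\sup u_0-\inf u_0)$, these values are taken at parameters $\beta\ge\beta_0$, where $\beta_0>0$ does not depend on $f$. So $\sigma>0$ for all of them if $f$ is close enough to $A$. Theorem~\ref{t.C} applies to all $\beta$ simultaneously. We conclude that almost every map near $A$ has equilibrium states with non-degenerate Gaussian fluctuations. It also has, for each $D\in\{1,\dots,d-1\}$, an equilibrium state of dimension $D$ whose fluctuations are not Gaussian.

\end{document}
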